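\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mP}{\bm{P}}
\newcommand{\hP}{\widehat{\bm{P}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\one}{\bm{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Maximal Statistical--Computational Gap\\ for Multi-Source Matrix Integration}
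\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multi-source matrix integration asks for an estimate of a low-rank matrix from noisy overlapping blocks. Recent methods use all overlaps at once, and on random signals they appear to come close to the statistical limit. We show that no efficient method can do so for all overlap patterns, assuming the hardness of learning with errors (LWE) with polynomial modulus. For every fixed rank $d\ge3$ we construct explicit patterns with the following property. When the latent positions are independent standard Gaussian vectors and the noise has unit variance, the $N\times N$ signal can be estimated with relative squared error $N^{-c}$. Yet every polynomial-time estimator has relative squared error at least $1-N^{-c}$, essentially that of the zero matrix. Earlier hardness results for matrix completion choose the matrix adversarially, whereas here only the pattern is designed. The proof arranges the sources into a linkage with random dimensions that evaluates a knapsack function, and then switches this function to a lossy mode without visibly changing the Gaussian prior. The same gap holds for ordinary noisy matrix completion and for rectangular matrices whose sources share only rows.
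\end{abstract}

\tableofcontents

\section{Introduction}

Data on a large population of entities often arrive in pieces. Hospitals record co-occurrences for different sets of clinical concepts, single-cell experiments cover different cells and features, and a subject in a health study may have only some modalities measured. A common model for such data is \emph{matrix integration}: each source sees a noisy block of one low-rank matrix, and the task is to estimate the whole matrix. A large block reveals the latent positions of its own entities up to a change of coordinates. The difficulty lies in aligning the sources through the entities that they share.

The pattern of blocks is rarely under the analyst's control. One would therefore like an efficient method that extracts essentially all of the information in the overlaps, whatever the pattern. This is too much to ask for adversarial matrices, but it has remained a plausible goal for typical ones, such as matrices with Gaussian factors. We show that it is unattainable in every rank $d\ge3$, under the standard assumption of lattice cryptography.

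\paragraph{Prior work}
Earlier integration methods align the sources in pairs, in sequence, through common anchors, or along a spanning tree \cite{BY,ZCL,LTT,ZT}. The last of these is known as CMMI. Our starting point is the work of Zheng, De and Kunisky \cite{ZDK}, whose method GSMMI fits all alignments jointly from all nonempty overlaps. They prove lower bounds for detection in rank one and find that GSMMI is empirically near-optimal.

The theory of random signals with inhomogeneous noise points in the same direction. For block-constant variance profiles and a Gaussian prior, the statistical threshold found in \cite{GKKZ} is attained in rank one by a spectral method \cite{MKK}. Low-degree lower bounds for more general profiles appear in \cite{DK}. In this literature the suspected computational gaps come from the prior, for example from sparsity, and not from the pattern.

For deterministic patterns, identifiability of generic matrices is studied in \cite{SC,PBN}. The authors of \cite{PBN} note that it is unknown whether practical algorithms reach the identifiable regime. Chatterjee \cite{Cha} characterizes the patterns from which \emph{all} bounded low-rank matrices can be approximately recovered, and shows that a convex program succeeds on them. In the other direction, low-rank completion is NP-hard \cite{Pee}, and it stays hard under incoherence, rank slack and additive error \cite{HMRW,CH}. These reductions use highly structured matrices, and give no information about random ones.

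Lattice assumptions have been used to prove hardness for Gaussian mixtures \cite{BRST}, sparse regression \cite{GVV} and symmetric perceptrons \cite{VV}. In those problems a dense Gaussian matrix of growing dimension is part of the input. In ours the rank is constant and the Gaussian vectors are the unknowns.

We borrow two ideas. The first is that a knapsack function can be made \emph{lossy} by replacing its matrix with an LWE matrix \cite{PW,GKPV,AKPW}. Our regime, with $n$ bits and order $n/\log n$ equations, is that of Micciancio and Peikert \cite{MP}. The second is that the foldings of a chain of bars encode a subset sum, as in Saxe's reduction for graph embedding \cite{Sax}.

\paragraph{Contributions and organization}
We construct patterns on which almost exact recovery of a Gaussian rank-$d$ matrix is statistically possible, while no polynomial-time estimator improves appreciably on the zero matrix (Theorem~\ref{thm:main}). To our knowledge this is the first hardness result for constant-rank matrix integration or completion in which the matrix is drawn from the Gaussian prior. It applies to all polynomial-time algorithms, and it rests on an assumption that follows from the worst-case hardness of lattice problems.

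The main new ingredient is a way to carry out a dense linear computation in three latent dimensions when none of the coefficients may be chosen. Section~\ref{sec:design} gives the model and the construction. Section~\ref{sec:theory} states the gap and the two unconditional results behind it. Section~\ref{sec:ext} treats matrix completion and rectangular matrices. All proofs are in Appendix~\ref{app}.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. Logarithms are natural, and information is measured in nats.

\paragraph{Asymptotics}
Limits are taken as the size parameter $n$ tends to infinity with all other parameters fixed. The letter $C$ denotes constants that depend only on the rank $d$. The same is true of the exponents in $n^{O(1)}$ and $M^{O(1)}$. A quantity is \emph{negligible} if it is $n^{-\omega(1)}$.

\paragraph{Linear algebra}
We use $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. For vectors in $\RR^3$ we put $[a,b,c]=\ip{a}{b\times c}$. The all-ones vector is $\one$.

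\section{Methodology and proposed design}\label{sec:design}

Fix $d\ge3$. There are $N$ entities with independent latent positions $x_u\sim\cN(0,\bm I_d)$. These are the rows of $\bm X$, and the signal is $\mP=\bm X\bm X^\top$. A \emph{design} is a list of sets $\cU_1,\dots,\cU_m\subseteq[N]$, known to the estimator. As in \cite{ZDK}, source $i$ reports
\begin{equation}\label{eq:model}
\bm A^{(i)}=\mP_{\cU_i,\cU_i}+\bm N^{(i)}.
\end{equation}
The noise matrices are independent and symmetric, with independent $\cN(0,1)$ entries on and above the diagonal. We write $\bm A$ for all of the data and measure an estimator by
\[
\cR(\hP)=\frac{\E\|\hP-\mP\|_F^2}{\E\|\mP\|_F^2}.
\]
The zero matrix has $\cR=1$.

\subsection{Revisiting alignment through overlaps}

Each of our sources consists of a \emph{template} $\cS$ of \emph{core} entities, which may be shared, and a set $\cZ$ of $h$ \emph{private} entities, which occur in no other source. We call $h$ the \emph{weight} of the source. Private positions are isotropic, so the law of the source's data depends on the core only through the Gram matrix of $\cS$. Inner products can be estimated to accuracy about $h^{-1/2}$ by
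\begin{equation}\label{eq:Ghat}
\hG_{uv}=\frac1{|\cZ\setminus\{u\}|}\sum_{z\in\cZ\setminus\{u\}}A_{uz}A_{vz}-1_{\{u=v\}},
\qquad u\in\cS\cup\cZ,\ v\in\cS .
\end{equation}

A source thus behaves like a rigid body whose shape is measured with a precision that we can choose. Two bodies that share $d$ entities can be aligned directly. If they share $d-1$ entities, a reflection is left undetermined. If they share $d-2$, a planar rotation is undetermined as well. We use the first ambiguity to store bits and the second to transmit small motions.

\subsection{Our proposed design}

The design depends on a constant $\kappa\in(0,1)$, a large constant integer $D$, and a power of two $k\to\infty$. Put
\[
n=k^2,\qquad \delta=n^{-D},\qquad 2^L=32/\delta,\qquad J=\lfloor\kappa n/\log n\rfloor,\qquad h_0=\lceil\kappa\delta^{-2}\rceil .
\]
There are $n$ \emph{links}. Each link has its own copy of the following core entities.
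\begin{itemize}
\item \emph{Anchors} $F=\{a_1,\dots,a_n\}$. We put $K=\{a_1,\dots,a_{d-3}\}$, which is empty if $d=3$.
\item \emph{Arms} $p_{i,1},\dots,p_{i,L}$ for $i\in[n]$. We put $p_{i,0}=a_{d-1}$ and call $g_i=p_{i,L}$ the \emph{tip}.
\item \emph{Trees} indexed by $j\in[J]$. Start from a complete binary tree with $n$ leaves. Give its $i$th leaf two children: the tip $g_i$, which all trees share, and a new entity $t_{ji}$, called a \emph{tuner}. Finally add a \emph{root} $o_j$, whose children are the old top vertex and a new entity $b_j$. The $2n$ entities that have children are called \emph{nodes}.
\end{itemize}
The sources are listed below. Here $F^+$ is the anchor set of the next link, and is empty for the last link.
\begin{center}\small
\begin{tabular}{llll}
\toprule
Source & Template & One for each & Weight\\
\midrule
hinge & $K\cup\{a_{d-2},p_{i,s-1},p_{i,s}\}$ & $i\in[n]$, $s\in[L]$ & $\delta^{-3}$\\
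bar & $K\cup\{v,c\}$ & node $v$ and child $c$ & $\delta^{-3}$\\
locator & $F\cup\{v\}$ & $v=t_{ji}$, $b_j$ or $o_j$ & $\delta^{-3}$\\
locator & $F\cup\{v\}$ & tip $v$ & $h_0$\\
locator & $F\cup\{v\}$ & node $v$ other than a root & $\delta^{-1}$\\
bridge & $\{a_1,\dots,a_{d-1},p_{1,1}\}\cup F^+$ & link & $\delta^{-4}$\\
\bottomrule
\end{tabular}
\end{center}
We call the private entities of the bridges the \emph{payload}. Let $\bm Z$ be the matrix of their positions, and let $\mP_\star$ be $\bm Z\bm Z^\top$ padded with zeros to size $N\times N$. Each link has $O(n^2\delta^{-3})$ other entities. Hence for $D\ge3$,
\begin{equation}\label{eq:payload}
N=(1+o(1))\,n\delta^{-4},\qquad \E\|\mP-\mP_\star\|_F^2=O(N^2/n).
\end{equation}

The design works as follows. An arm can be folded in $2^L$ ways without changing the shape of any hinge. The locator of its tip excludes all but a bounded number of these on average. The surviving foldings move the tip by only about $\delta$, but they may bend the first hinge in opposite directions. For arm $1$, that choice reflects all later links.

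Each tree converts small motions of the tips into a motion of its root. To first order, this motion is a linear form with random coefficients. The root is located to accuracy $\delta^{3/2}$, so it reports the value of that form. The other nodes are located to accuracy $\delta^{1/2}$, which removes their own reflection ambiguities but is too coarse to show the motion. Aligning two consecutive links therefore leads to a knapsack problem with order $n$ bits and $J$ equations.

\section{Theoretical results}\label{sec:theory}

\subsection{The gap}

Estimators may be randomized. A polynomial-time estimator reads each observation to polynomially many bits. We use the decision form of LWE with polynomial modulus.

\begin{Assumption}\label{as:lwe}
Fix an integer $\nu\ge2$, and let $q$ be the least prime with $q\ge k^\nu$. Let $J$ be polynomially bounded in $k$. Let $\bm B\in\ZZ_q^{J\times k}$, $s\in\ZZ_q^k$ and $u\in\ZZ_q^J$ be uniform, and let $e\in\ZZ^J$ have $\cN(0,k^2)$ entries rounded to the nearest integer, all independently. For every such $\nu$ and $J$, every randomized polynomial-time algorithm has advantage $k^{-\omega(1)}$ in distinguishing $(\bm B,\bm Bs+e \bmod q)$ from $(\bm B,u)$.
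\end{Assumption}

A violation of this assumption would yield efficient algorithms for approximating worst-case lattice problems within polynomial factors, by the quantum reduction of \cite{Reg} or the classical reduction of \cite{BLPRS}. Our proofs use only the assumption as stated.

\begin{Theorem}[Maximal gap]\label{thm:main}
For every $d\ge3$ there are constants $\kappa$, $D$ and $c>0$ such that, for large $n$, every source of the design has at least $N^{1/5}$ entities and the following hold in model \eqref{eq:model}.
\begin{enumerate}
\item[(i)] Some estimator satisfies $\cR(\hP)\le N^{-c}$.
\item[(ii)] Under Assumption~\ref{as:lwe}, every polynomial-time estimator satisfies $\cR(\hP)\ge1-N^{-c}$ for all sufficiently large $n$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Part (ii) covers spectral methods, semidefinite relaxations, CMMI, and GSMMI run for polynomially many iterations. Every block on its own is easy, since its signal eigenvalues have order $|\cU_i|$ and its noise has norm of order $|\cU_i|^{1/2}$. In particular, detecting the signal is trivial. Detection thresholds therefore do not govern the difficulty of integration on general designs.
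\end{Remark}

\begin{Remark}
The theorem rules out a method that is near-optimal on every design. It does not say that the designs met in practice are hard. Our construction depends on overlaps of fewer than $d$ entities, and the exponent $c$ is small. We do not know whether such a gap exists in rank one or two.
\end{Remark}

\subsection{Upper bound on the statistical risk}

\begin{Theorem}[Recovery by exhaustive search]\label{thm:upper}
For every $d\ge3$ and $\kappa\in(0,1)$, and all sufficiently large $D$, some estimator satisfies $\cR(\hP)=O(1/n)$. It depends on the data only through the statistics \eqref{eq:Ghat}.
\end{Theorem}

The estimator searches for a configuration of each link that fits all local measurements. Only $e^{O(n)}$ foldings fit the tip locators, with an exponent that does not depend on $D$. A wrong folding fits each root with probability at most $\delta^{1/4}$, so none survives when $D$ is large.

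\subsection{Lower bound for efficient estimators}

The lower bound comes from a second ensemble of latent positions, under which recovery is statistically impossible. Let $q$ be the least prime with $q\ge1/\delta=k^{2D}$. A \emph{lossy matrix} is
\[
\bm T=\bm B\bm S+\bm E \bmod q,
\]
where $\bm B\in\ZZ_q^{J\times k}$ and $\bm S\in\ZZ_q^{k\times n}$ are uniform and $\bm E\in\ZZ^{J\times n}$ has rounded $\cN(0,k^2)$ entries, all independently.

\begin{Theorem}[A sampler with two modes]\label{thm:sampler}
For every $d\ge3$ there is $\kappa\in(0,1)$ such that the following holds for all sufficiently large $D$. There is a randomized procedure, using polynomially many real operations, that maps $n$ matrices in $\ZZ_q^{J\times n}$ to a pair $(\bm Z,\bm A)$. The matrix $\bm Z$ always has independent standard Gaussian entries. Moreover:
\begin{enumerate}
\item[(a)] If the inputs are independent and uniform, then $(\bm Z,\bm A)$ is within total variation $O(1/n)$ of its law in model \eqref{eq:model}.
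\item[(b)] If the inputs are independent lossy matrices, then $\E\big\|\E[\mP_\star\mid\bm A]\big\|_F^2=O(N^2/n)$.
\end{enumerate}
\end{Theorem}

The procedure writes its input into the low-order digits of the tree coefficients. In mode (b), each root then reveals only $C\log n$ nats, apart from a term shared by all roots that is $o(n)$. This bound does not grow with $D$, although the precision of the root does. That difference is what allows Theorems~\ref{thm:upper} and~\ref{thm:sampler} to hold for the same design.

\section{Extensions to matrix completion and rectangular matrices}\label{sec:ext}

Model \eqref{eq:model} observes some entries more than once, and it includes the diagonal. Neither feature is needed, and neither is symmetry.

In \emph{ordinary matrix completion}, one observes $P_{uv}+\cN(0,1)$ once for each pair in a fixed set $\Omega$. We take $\Omega$ to be the set of pairs $u\ne v$ that lie in a common source and include a private entity. Each such pair lies in exactly one source.

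For the \emph{rectangular model}, split the payload of each bridge into two equal halves. The rows are the core entities and the first halves. The columns are all remaining entities. The target is the resulting submatrix of $\mP$, which is a product of two independent standard Gaussian factors with $d$ columns. Each source reports only the entries of its block that pair a row with a column. No column is shared, as in the multimodal setting of \cite{ZDK}. The risk is normalized by the expected squared norm of the target.

\begin{Theorem}\label{thm:ext}
Parts (i) and (ii) of Theorem~\ref{thm:main} hold for ordinary matrix completion on $\Omega$ and for the rectangular model.
\end{Theorem}

\appendix
\section{Proof of main results}\label{app}

The constants are chosen in the following order. First $M=n^{C_0}$ is fixed by Lemma~\ref{lem:good}, with $C_0\ge1$ depending only on $d$. Next we choose $\kappa$, and last $D$. We always take $D$ large enough that each of the finitely many factors written $M^{O(1)}$ is at most $\delta^{-1/10}$.

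\subsection{Preliminaries on the geometry of a link}

\paragraph{Coordinates}
Apply Gram--Schmidt to the positions of $a_1,\dots,a_d$. The resulting basis is Haar distributed, and it is independent of the coordinates of the link's entities in that basis. For entities other than $a_1,\dots,a_d$, these \emph{link coordinates} are independent standard Gaussian vectors. When discussing one link, we write $x_v$ for link coordinates and $y_v\in\RR^3$ for the last three entries of $x_v$.

The vector $y_{a_{d-2}}$ lies on the first axis of $\RR^3$. We describe points of $\RR^3$ by their height, radius and azimuth about this axis, so that $y_{a_{d-1}}$ has azimuth zero. Let $\alpha_{i,s}$ be the increment in azimuth from $p_{i,s-1}$ to $p_{i,s}$. The increments are independent and uniform on the circle, and they are independent of the heights and radii. Let $R_i$ be the radius of the tip $g_i$.

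\paragraph{Refolding}
To \emph{refold} arm $i$ by $\varsigma\in\{\pm1\}^L$ is to replace each $\alpha_{i,s}$ by $\varsigma_s\alpha_{i,s}$ and keep all other coordinates. This preserves the Gram matrix of every hinge template. Let $\Delta_i(\varsigma)$ be the resulting displacement of $y_{g_i}$. If $\varsigma\ne\one$, the tip turns through a uniform angle $\phi$ that is independent of $R_i$, and $\|\Delta_i(\varsigma)\|=2R_i|\sin(\phi/2)|$. Therefore
\begin{equation}\label{eq:small}
\PP(\|\Delta_i(\varsigma)\|\le x)\le \E\frac{x}{2R_i}\le x\qquad(\varsigma\ne\one,\ x>0).
\end{equation}

\paragraph{Transport and linear response}
Let $v$ be a node with children $c,c'$. Its three \emph{invariants} are $\ip{y_v}{y_c}$, $\ip{y_v}{y_{c'}}$ and $\|y_v\|^2$. If the children move, the \emph{transport} of $y_v$ is the vector that keeps these invariants and the sign of $[y_c,y_{c'},y_v]$. If there is no such vector, we say that the transport fails and we leave $y_v$ unchanged. Let $\bm Y_v$ be the matrix with rows $y_c,y_{c'},y_v$, and put
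\[
\gamma_v=1+3\|\bm Y_v^{-1}\|(1+\|y_v\|).
\]

If only $y_c$ moves, by $\Delta$, then to first order the transport moves $y_v$ by
\[
-\frac{\ip{y_v}{\Delta}}{[y_c,y_{c'},y_v]}\;y_{c'}\times y_v .
\]
Consider the path $g_i=v_0,v_1,\dots,v_r=o_j$ in tree $j$, where $r=\log_2n+2$. Let $w_s$ be the child of $v_s$ other than $v_{s-1}$, so that $w_1=t_{ji}$ and $w_r=b_j$. Iterating the last formula shows that tip displacements $\Delta_1,\dots,\Delta_n$ move the root, to first order, by $f_j\sum_iH_{ji}(\Delta_i)$, where
\[
H_{ji}(\Delta)=\ip{y_{v_1}}{\Delta}\prod_{s=1}^{r-1}\omega_s,\qquad
\omega_s=-\frac{[y_{v_{s+1}},y_{w_s},y_{v_s}]}{[y_{v_{s-1}},y_{w_s},y_{v_s}]},\qquad
f_j=-\frac{y_{b_j}\times y_{o_j}}{[y_{v_{r-1}},y_{b_j},y_{o_j}]}.
\]

The tuner $t_{ji}$ enters only $H_{ji}$, and only through
\[
\omega_1=-\frac{\ip{y_{t_{ji}}}{\xi}}{\ip{y_{t_{ji}}}{\xi'}},\qquad \xi=y_{v_1}\times y_{v_2},\quad \xi'=y_{v_1}\times y_{v_0}.
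\]
This is a ratio of two centered jointly Gaussian variables. It therefore has a Cauchy law, with some location and with scale
\[
\rho=\frac{\|\xi\times\xi'\|}{\|\xi'\|^2}\ge\frac{|[y_{v_0},y_{v_1},y_{v_2}]|}{\|y_{v_1}\|\,\|y_{v_0}\|^2}.
\]
Put $\Lambda_{ji}=\rho\prod_{s=2}^{r-1}|\omega_s|$. We have shown:
\begin{quote}
$(\ast)$ Condition on all core entities except the tuners, and fix vectors $\Delta_i$. Then the variables $H_{ji}(\Delta_i)$ are independent over $(j,i)$ and Cauchy, with scales $\Lambda_{ji}|\ip{y_{v_1}}{\Delta_i}|$.
\end{quote}

\paragraph{Good links}
We call a link \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(G1)] All core positions have norm at most $\log n$. The anchors satisfy $\sum_{a\in F}x_ax_a^\top\succeq\frac n2\bm I$ and $\sum_{a\in F}\|x_a\|^8\le Cn$. The $d\times d$ matrices of positions of $(a_1,\dots,a_d)$ and of $(a_1,\dots,a_{d-1},p_{1,1})$ have least singular value at least $1/M$. All radii along the arms, and all $|\sin\alpha_{i,s}|$, are at least $1/M$.
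\item[(G2)] Along every path from a tip to a root, $\prod_{s=1}^r\gamma_{v_s}\le M$.
\item[(G3)] For all $j$, $i$ and $\varsigma\ne\one$, we have $\Lambda_{ji}|\ip{y_{v_1}}{\Delta_i(\varsigma)}|\ge\delta/M$.
\end{enumerate}
Condition (G3) does not involve the tuners. By Lemma~\ref{lem:good}, a link is good with probability $1-O(n^{-2})$. Lemma~\ref{lem:linear} controls the error of the first-order formula on good links.

\subsection{Proof of Theorem~\ref{thm:main}}

Take $\kappa$ from Theorem~\ref{thm:sampler}, and take $D$ large enough for Theorems~\ref{thm:upper} and~\ref{thm:sampler}. Put $c=1/(8D+4)$. By \eqref{eq:payload}, we have $n^{-1/2}=o(N^{-c})$, and the smallest weight $\delta^{-1}$ exceeds $N^{1/5}$. Part (i) is Theorem~\ref{thm:upper}.

For part (ii), let $\hP$ be a polynomial-time estimator. Outside an event of probability $e^{-\Omega(N)}$ we have $\|\mP\|_F\le\|\bm X\|_F^2\le2dN$. Projecting $\hP$ onto the Frobenius ball of radius $2dN$ therefore increases its risk by at most $e^{-\Omega(N)}$. We may thus assume that $\|\hP\|_F\le2dN$.

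Let $\Phi$ be $N^{-2}\ip{\hP}{\mP_\star}$, clipped to $[-4d^2,4d^2]$. The matrix $\bm Z$ is Gaussian in the model and in both modes of the sampler, so clipping changes the mean by only $e^{-\Omega(N)}$. In mode (b),
\[
|\E\Phi|\le \frac{2d}{N}\,\E\big\|\E[\mP_\star\mid\bm A]\big\|_F+e^{-\Omega(N)}=O(n^{-1/2}).
\]

Consider the test that runs the sampler, applies $\hP$ to $\bm A$, and accepts with probability $\frac12+\Phi/(8d^2)$. It takes time polynomial in $k$. Change the $n^2$ input columns from lossy to uniform one at a time, and apply Assumption~\ref{as:lwe} with $\nu=2D$ at each step. This shows that the acceptance probabilities in the two modes differ negligibly. By Theorem~\ref{thm:sampler}(a), $\E\Phi=O(n^{-1/2})$ in model \eqref{eq:model}. Together with \eqref{eq:payload}, this gives
\begin{equation}\label{eq:corr}
\E\ip{\hP}{\mP}=O(N^2n^{-1/2}).
\end{equation}
Since $\E\|\hP-\mP\|_F^2\ge\E\|\mP\|_F^2-2\E\ip{\hP}{\mP}$ and $\E\|\mP\|_F^2\ge dN^2$, we obtain $\cR(\hP)\ge1-O(n^{-1/2})$.

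It remains to note that the test can be run in finite precision. In both modes, all links of the sampler below are good with probability $1-O(1/n)$. On that event its continuous operations have Lipschitz constants polynomial in $n$, except for the evaluation of $H_{ji}$ at rejected tuners. Outside a further negligible event, the denominators in those evaluations exceed $2^{-k}$, and every azimuth and Cauchy variable is at distance at least $2^{-k}$ from the thresholds with which it is compared. Polynomial precision then reproduces all discrete choices, and reproduces $\bm Z$ and the noiseless data to within $2^{-n}$. Unit Gaussian noise is added last, and $\Phi$ is Lipschitz in $\bm Z$. Hence rounding changes $\E\Phi$ by $O(1/n)$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

\paragraph{Local estimates}
Given $x_u$ and $x_v$, the summands in \eqref{eq:Ghat} are independent products of two Gaussian variables, and $\hG_{uv}$ is unbiased for $\ip{x_u}{x_v}$. Except with negligible probability, all $N$ positions have norm at most $\log n$. By Bernstein's inequality, except with negligible probability, every source of weight $h$ satisfies
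\begin{equation}\label{eq:fit1}
|\hG_{uv}-\ip{x_u}{x_v}|\le nh^{-1/2}\qquad\text{for all }u\in\cS\cup\cZ,\ v\in\cS .
\end{equation}

For the tip locators we need an averaged bound without the factor $n$. Condition on anchors that satisfy (G1). The variables
\[
\zeta_i=\frac{h_0}{n}\sum_{a\in F}\big(\hG_{g_ia}-\ip{x_{g_i}}{x_a}\big)^2
\]
are then independent. By the Jensen and Marcinkiewicz--Zygmund inequalities,
\[
\E\zeta_i^4\le \frac Cn\sum_{a\in F}(1+\|x_a\|)^8\le C .
\]
A fourth-moment bound for $\sum_i\zeta_i$ gives a constant $C_*=C_*(d)$ such that, with probability $1-O(n^{-2})$,
\begin{equation}\label{eq:fit2}
\sum_{i\in[n]}\sum_{a\in F}\big(\hG_{g_ia}-\ip{x_{g_i}}{x_a}\big)^2\le C_*n^2/h_0 .
\end{equation}

\paragraph{Decoding one link}
Choose any positions $x'$ for the core of the link, with $a_1,\dots,a_d$ in Gram--Schmidt form, that satisfy \eqref{eq:fit2} and satisfy \eqref{eq:fit1} on the templates of all hinges, bars and locators. For definiteness take the lexicographically least solution, and output $\hP=0$ if there is none. Suppose that the link is good and that the true positions satisfy these inequalities. Below, $\beta$ denotes a bound of the form $M^{O(1)}\delta^{3/2}$, which may grow from line to line.

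By (G1), the Cholesky factorization is $M^{O(1)}$-Lipschitz near the Gram matrix of $a_1,\dots,a_d$. Hence $\|x'_a-x_a\|\le\beta$, first for these $d$ anchors and then for all anchors. It follows that an entity with a locator of weight $h$ satisfies $\|x'_v-x_v\|\le M^{O(1)}h^{-1/2}$. This is at most $\beta$ for the tuners, the $b_j$ and the roots, and at most $\delta^{1/4}$ for all nodes.

Every hinge and bar contains $K$. So the first $d-3$ coordinates of every core entity are correct to within $\beta$, and so are the invariants of every node. In the same way, the hinges determine all heights, radii and $\cos\alpha_{i,s}$ to within $\beta$. By (G1), they determine each $\alpha_{i,s}$ to within $\beta$, up to sign. There are thus sign vectors $\varsigma_i$ such that arm $i$ of $x'$ is within $\beta$ of the true arm refolded by $\varsigma_i$.

Apply \eqref{eq:fit2} to both $x$ and $x'$, and use $\sum_ax_ax_a^\top\succeq\frac n2\bm I$. This gives $\sum_i\|x'_{g_i}-x_{g_i}\|^2\le18C_*n/h_0$ for large $n$. Therefore
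\begin{equation}\label{eq:list}
\sum_i\|\Delta_i(\varsigma_i)\|^2\le C_1n\delta^2,\qquad C_1=40C_*/\kappa .
\end{equation}
Now apply Lemma~\ref{lem:linear} with $\tau=\sqrt{C_1n}\,\delta+\beta$. Each root of $x'$ is within $\beta$ of the truth, so
\begin{equation}\label{eq:roots}
\Big|\sum_iH_{ji}(\Delta_i(\varsigma_i))\Big|\le M^{O(1)}\delta^{3/2}\le\delta^{7/5}\qquad\text{for all }j\in[J].
\end{equation}

\paragraph{Excluding wrong foldings}
By \eqref{eq:small}, $\E\exp(-\|\Delta_i(\varsigma)\|^2/\delta^2)\le\delta$ for $\varsigma\ne\one$. The arms are independent, so the expected number of tuples $(\varsigma_1,\dots,\varsigma_n)$ that satisfy \eqref{eq:list} is at most
\[
e^{C_1n}\,\E\sum_{\varsigma_1,\dots,\varsigma_n}\exp\Big(-\sum_i\|\Delta_i(\varsigma_i)\|^2/\delta^2\Big)\le e^{C_1n}(1+2^L\delta)^n\le e^{(C_1+4)n}.
\]

Condition on all core entities except the tuners, and assume (G3). Fix a tuple with some $\varsigma_i\ne\one$. By $(\ast)$, the $J$ sums in \eqref{eq:roots} are independent Cauchy variables of scale at least $\delta/M$. Each satisfies \eqref{eq:roots} with probability at most $M\delta^{2/5}\le\delta^{1/4}$. So the probability that (G3) holds and some such tuple satisfies both \eqref{eq:list} and \eqref{eq:roots} is at most
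\[
e^{(C_1+4)n}\delta^{J/4}\le\exp\big((C_1+4-\kappa D/8)\,n\big).
\]
This is at most $e^{-n}$ when $D\ge8(C_1+5)/\kappa$. Hence, with probability $1-O(n^{-2})$, every $\varsigma_i$ equals $\one$. In particular, $x'$ is then within $\beta$ of the truth at the anchors and at $p_{1,1}$.

\paragraph{Joining the links}
With probability $1-O(1/n)$, this holds in all $n$ links. The bridge of link $\ell$ contains the well-conditioned basis $a_1,\dots,a_{d-1},p_{1,1}$. For any other entity $u$ of that bridge, solve $\ip{\widehat x_u}{x'_v}=\hG_{uv}$ as $v$ ranges over this basis. The solution gives the link-$\ell$ coordinates of $u$ to within $\beta$.

We now know the first $d$ anchors of link $\ell+1$ in both coordinate systems. This determines the orthogonal change of coordinates between the two links to within $\beta$. A product of at most $n$ such estimates has error at most $2n\beta$. We therefore obtain all payload positions, in the coordinates of the first link, to within $\delta$.

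Let $\hP$ be the Gram matrix of these estimates, padded with zeros and projected onto the Frobenius ball of radius $2dN$. If all steps succeed and $\|\bm X\|_F^2\le2dN$, then
\[
\|\hP-\mP\|_F^2\le O(N^2\delta^2\log^2n)+\|\mP-\mP_\star\|_F^2 .
\]
The complementary event has probability $O(1/n)$, and on it the loss is at most $(2dN+\|\bm X\|_F^2)^2$. By \eqref{eq:payload}, $\cR(\hP)=O(1/n)$. \qed

\subsection{Proof of Theorem~\ref{thm:sampler}}

\paragraph{The sampler}
Put $\eta=\delta/(Mn)$, and cut the circle into $1/\delta$ equal \emph{bins}. For each link independently, with its input matrix $\bm T$, do the following.
\begin{enumerate}
\item Draw the link coordinates of the core from the prior. For each $i$, draw $\varsigma_i$ uniformly among the sign vectors whose refolding leaves the azimuth of $g_i$ in the same bin. Put $\Delta_i=\Delta_i(\varsigma_i)$, so that $\|\Delta_i\|\le2\pi\delta R_i$. Call $i$ \emph{active} if $\varsigma_i\ne\one$.
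\item For each active $i$ and each $j$, redraw the tuner $t_{ji}$ from the prior until
\[
Q_{ji}:=\lfloor qH_{ji}(\Delta_i)/\eta\rfloor\equiv T_{ji}\pmod q,
\]
giving up after $nq$ trials. For inactive $i$ put $Q_{ji}=0$. Call the resulting positions $x_v$ the \emph{base}.
\item Draw $\epsilon\in\{0,1\}^n$ uniformly. Refold arm $i$ by $\varsigma_i$ whenever $\epsilon_i=1$, and transport the nodes from the bottom up. Call the resulting positions $x_v^\epsilon$.
\item Using fresh Gaussian private entities and fresh noise, generate the data of the hinges and bars from $x$, and the data of the locators from $x^\epsilon$.
\end{enumerate}

To join the links, draw independent Haar orthogonal matrices $\bm U_\ell$ and place the base of link $\ell$ at the points $\bm U_\ell x_v$. Generate the data of each bridge from these points, fresh Gaussian payload positions $z$, and fresh noise. Let $e_\ell$ be the last column of $\bm U_\ell$. Let $\chi_\ell$ be the indicator that, in link $\ell$, $\epsilon_1=1$ and the first sign of $\varsigma_1$ is $-1$. Define
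\[
\bm O_1=\bm I,\qquad \bm O_{\ell+1}=\bm O_\ell(\bm I-2\chi_\ell e_\ell e_\ell^\top).
\]
The row of $\bm Z$ for a payload entity of bridge $\ell$ is $\bm O_{\ell+1}z$. These rows are independent standard Gaussian vectors. Since $2^L$, $q$ and $N$ are polynomial in $n$, so is the number of operations.

\paragraph{Effect of the tuning}
If $H$ is Cauchy with scale $\sigma$, then the fractional part of $H/\eta$ has a density whose $l$th Fourier coefficient has modulus $e^{-2\pi|l|\sigma/\eta}$. Under (G3), the scales in step 2 satisfy $\sigma/\eta\ge n$. Each residue of $Q_{ji}$ thus has probability $(1+O(e^{-n}))/q$ in each trial. So a tuning fails with probability $O(e^{-n/2})$. Moreover, if $T_{ji}$ is uniform, then the conditional law of the tuned $t_{ji}$ is within total variation $O(e^{-n/2})$ of the prior.

Let $\mathcal E$ be the event that the base is good and all tunings succeed. In mode (b), we also require that $\max_{j,i}|E_{ji}|\le n$. Then
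\begin{equation}\label{eq:E}
\PP(\mathcal E)=1-O(n^{-2})\qquad\text{in both modes.}
\end{equation}
Indeed, in mode (b) each single entry $T_{ji}$ is within total variation $q^{-k}$ of uniform, since $q$ is prime and the $i$th column of $\bm S$ is zero with probability $q^{-k}$. Each event in the union bound of Lemma~\ref{lem:good} involves at most one tuner, so that bound applies in both modes up to a negligible error. The condition on $\bm E$ fails with negligible probability.

On $\mathcal E$, the tips move by at most $\tau=2\pi\delta\log n$. By Lemma~\ref{lem:linear}, for every $\epsilon$ all transports succeed and
\begin{equation}\label{eq:moved}
\|y_v^\epsilon-y_v\|\le M^{O(1)}\delta\ \text{ for all nodes }v,\qquad
\Big\|y_{o_j}^\epsilon-y_{o_j}-\frac{\eta}{q}(\bm Q\epsilon)_jf_j\Big\|\le M^{O(1)}\delta^2 .
\end{equation}
The second bound also uses $|H_{ji}(\Delta_i)-\eta Q_{ji}/q|\le\eta/q\le\eta\delta$.

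\paragraph{Part (a): uniform inputs}
The entries of $\bm T$ are independent, so omitting step 2 changes the joint law of the base and the $\varsigma_i$ by $O(n^{-2})$ in total variation. Omit it, and fix $\epsilon$. By Lemma~\ref{lem:fold}, the refolded arms have the prior law.

Expose the nodes from the bottom up. Given everything exposed earlier, $y_v$ is a fresh Gaussian vector. Let $\theta_v$ be the parameter of Lemma~\ref{lem:transport} for the base and moved children of $v$. It is determined by what was exposed earlier. On a good link, $\theta_v\le M^{O(1)}\delta$ by Lemma~\ref{lem:linear}, so $\theta_v\le\delta^{3/4}$.

At each step, couple $y_v^\epsilon$ maximally with a vector that is standard Gaussian given the past. These auxiliary vectors are independent of each other and of the initial data. By Lemma~\ref{lem:transport}, the probability that any coupling fails is at most
\[
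\PP\big(\max_v\theta_v>\delta^{3/4}\big)+2nJ\cdot C\delta^{3/8}=O(n^{-2}).
\]
Thus $x^\epsilon$ is within total variation $O(n^{-2})$ of the prior for link coordinates.

Assign to the core of link $\ell$ the positions $\bm O_\ell\bm U_\ell x_v^\epsilon$. The matrix $\bm O_\ell$ depends only on earlier links. Hence the matrices $\bm O_\ell\bm U_\ell$ are independent Haar matrices, independent of all link coordinates. The assigned positions are therefore within total variation $O(1/n)$ of independent Gaussian vectors.

It remains to check that $(\bm Z,\bm A)$ has the correct conditional law given these positions. The locators were generated from the correct Gram matrices. So were the hinges and bars, provided that all transports succeed. For the bridges, note that flipping $\alpha_{1,1}$ negates the last link coordinate of $p_{1,1}$, and that this coordinate vanishes for $a_1,\dots,a_{d-1}$. Consequently, every entity of bridge $\ell$ is assigned $\bm O_{\ell+1}$ times the position from which its data were generated. This proves (a).

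\paragraph{Part (b): the information in one link}
Fix a link. Let $Y$ be the data from its hinges, bars and locators. Let $\cG$ consist of $\bm B,\bm S,\bm E$ and all randomness in steps 1--4 other than $\epsilon$ and the noise. The event $\mathcal E$ is determined by $\cG$. We claim that
\begin{equation}\label{eq:info}
I(\epsilon;Y\mid\cG)\le C\kappa n+o(n),
\end{equation}
where $C$ depends on neither $\kappa$ nor $D$.

By \eqref{eq:E}, values of $\cG$ outside $\mathcal E$ contribute $o(1)$. Fix a value of $\cG$ in $\mathcal E$, and put $\Xi=\bm Q\epsilon\in\ZZ^J$. Let $\epsilon'$ be $\epsilon$ with its inactive coordinates set to zero. Then
\[
\Xi\equiv\bm B(\bm S\epsilon')+\bm E\epsilon'\pmod q .
\]
The vector $\bm S\epsilon'$ takes at most $q^k$ values modulo $q$. Each coordinate of $\bm E\epsilon'$ takes at most $2n^2+1$ values. By Lemma~\ref{lem:linear},
\[
|\Xi_j|/q\le n(M^2\tau/\eta+1)\le M^{O(1)},
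\]
so $\lfloor\Xi_j/q\rfloor$ takes at most $M^{O(1)}$ values. These quantities determine $\Xi$. Its entropy is therefore at most
\begin{equation}\label{eq:entropy}
k\log q+CJ\log n\le o(n)+C\kappa n .
\end{equation}

Given $\epsilon$, the data $Y$ are Gaussian with identity covariance. Their mean depends on $\epsilon$ only through the entries $\ip{x_v^\epsilon}{x_u}$, $u\ne v$, in the locator of each $v$. Define $\widetilde x_v=x_v$, except that at each root we put $\widetilde y_{o_j}=y_{o_j}+(\eta/q)\,\Xi_jf_j$. Compare $Y$ with the Gaussian vector in which those entries are replaced by $\ip{\widetilde x_v}{x_u}$. The law of that vector depends on $\epsilon$ only through $\Xi$. Hence, for our fixed value of $\cG$,
\[
I(\epsilon;Y\mid\Xi)\le\frac12\sum_vW_v\,\E_\epsilon\|x_v^\epsilon-\widetilde x_v\|^2,
\]
where $W_v$ is the sum of $\|x_u\|^2$ over the other entities in the locator of $v$.

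We now average over $\cG$. A locator of weight $h$ has $\E W_v=d(h+n)$. For a tip, $W_{g_i}$ is independent of $R_i$, so the tips contribute at most
\[
\tfrac12\,n\cdot d(h_0+n)\cdot4\pi^2\delta^2\,\E R_1^2\le C\kappa n+o(n).
\]
By \eqref{eq:moved}, the roots contribute at most $M^{O(1)}\delta^{-3}\delta^4=o(1)$, and the other nodes contribute at most $M^{O(1)}\delta^{-1}\delta^2=o(1)$. The tuners and the $b_j$ do not move. Adding the entropy \eqref{eq:entropy} proves \eqref{eq:info}.

Choose $\kappa$ so that $C\kappa\le1/32$ in \eqref{eq:info}. The bits $\epsilon_i$ are independent given $\cG$, so $\sum_iI(\epsilon_i;Y\mid\cG)\le n/16$ for large $n$. The terms of this sum are equal. To see this, note that the automorphisms of the complete binary tree act transitively on $[n]$. Applying one of them simultaneously to the arms, the trees and the columns of $\bm S$ and $\bm E$ preserves the joint law of $(\epsilon,\cG,Y)$. By Pinsker's inequality, $\mu=\E[(-1)^{\epsilon_1}\mid\cG,Y]$ satisfies $\E\mu^2\le1/8$.

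Let $\pi_\ell=\PP(\chi_\ell=1\mid\cG,Y)$ for link $\ell$. It equals $(1-\mu)/2$ if the first sign of $\varsigma_1$ is $-1$, and it equals zero otherwise. By Lemma~\ref{lem:fold},
\begin{equation}\label{eq:uncertain}
\lambda:=\E[4\pi_\ell(1-\pi_\ell)]\ge\tfrac38-\tfrac18=\tfrac14 .
\end{equation}

\paragraph{Part (b): accumulation along the links}
Condition on $\bm A$, on $\cG$ for every link, on all $\bm U_\ell$, and on the unrotated payload positions. This extra conditioning can only increase the quantity in (b). The bridge data do not involve any $\epsilon$. So the $\chi_\ell$ are conditionally independent, with means $\pi_\ell$.

Take payload entities in bridges $\ell\le\ell'$, with distinct unrotated positions $z,z'$. The conditional mean of their entry of $\mP_\star$ is
\[
z^\top\bm M_{\ell+1}\cdots\bm M_{\ell'}z',\qquad \bm M_s=\bm I-2\pi_se_se_s^\top .
\]
The matrices $\bm M_s$ are symmetric and independent, and they are independent of $z,z'$. Each $e_s$ is uniform on the sphere and independent of $\pi_s$, because $\pi_s$ is a function of link coordinates and link data. Hence $\E\bm M_s^2=(1-\lambda/d)\bm I$, and the conditional mean has second moment $d(1-\lambda/d)^{\ell'-\ell}$. By \eqref{eq:uncertain},
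\[
\E\big\|\E[\mP_\star\mid\bm A]\big\|_F^2\le O(N)+\delta^{-8}\sum_{\ell,\ell'\in[n]}d\Big(1-\frac1{4d}\Big)^{|\ell-\ell'|}=O(N^2/n). \qquad\qed
\]

\subsection{Proof of Theorem~\ref{thm:ext}}

In both models the data are a subset of $\bm A$. For ordinary completion, part (ii) is then immediate. Part (i) holds because \eqref{eq:Ghat} uses only pairs in $\Omega$.

In the rectangular model, the target has expected squared norm of order $N^2$. Project an estimator onto the Frobenius ball of radius $2dN$ as before, and pad it with zeros. Then \eqref{eq:corr} gives part (ii).

For part (i), use \eqref{eq:Ghat} only for rows $u,v$, and let $z$ range over the columns of the source. The proof of Theorem~\ref{thm:upper} then gives estimates $\widehat x_u$ of all payload rows, in common coordinates, to within $\delta$. For a payload column $z$, let $\widehat x_z$ be the average of $A_{uz}\widehat x_u$ over the $\delta^{-4}/2$ payload rows $u$ of its bridge. By Bernstein's inequality, the average of $A_{uz}x_u$ is within $n\delta^2$ of $x_z$, except with negligible probability. Replacing $x_u$ by $\widehat x_u$ adds an error $O(\delta\log^2n)$. The last step of the proof of Theorem~\ref{thm:upper} now gives risk $O(1/n)$. \qed

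\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:good}
There is $C_0=C_0(d)$ such that the following holds with $M=n^{C_0}$, for all fixed $\kappa$ and $D$. The event that a link is not good is covered by polynomially many events, each involving at most one tuner, whose prior probabilities sum to $O(n^{-2})$.
\end{lemma}

\begin{proof}
The norm bounds in (G1) follow from Gaussian tails, applied to each entity separately. The two bounds on the anchors follow from fourth-moment bounds for sums of independent variables. Each of the $O(n^2)$ remaining quantities in (G1) is less than $x$ with probability at most $Cx$.

The absolute determinant of a standard Gaussian $3\times3$ matrix is a product of independent $\chi_1$, $\chi_2$ and $\chi_3$ variables. It therefore has finite moments of every order greater than $-1$. Since $\|\bm Y^{-1}\|\le\|\bm Y\|^2/|\det\bm Y|$, H\"older's inequality shows that $\gamma_{v_s}$, $|\omega_s|^{-1}$ and $\rho^{-1}$ have bounded moments of order $1/2$.

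Along a path, the factor with index $s$ depends only on $v_{s-1},v_s,v_{s+1}$ and $w_s$, where $\rho$ is given index $1$. So factors whose indices agree modulo $3$ are independent. Another application of H\"older's inequality gives
\[
\E\Big(\prod_s\gamma_{v_s}\Big)^{1/6}\le C^r,\qquad \E\Lambda_{ji}^{-1/6}\le C^r,\qquad\text{where }C^r=n^{O(1)}.
\]
For large $C_0$, Markov's inequality shows that each of the events $\prod_s\gamma_{v_s}>M$ and $\Lambda_{ji}<n^6/M$ has probability at most $n^{-4}$. There are at most $n^2$ paths.

Finally, $y_{v_1}$ is independent of the arms. By \eqref{eq:small}, for $\varsigma\ne\one$ and $0<x<1$,
\[
\PP\big(|\ip{y_{v_1}}{\Delta_i(\varsigma)}|\le x\big)\le\E\min\{1,x/\|\Delta_i(\varsigma)\|\}\le x(1+\log(1/x)).
\]
Take $x=\delta n^{-6}$ and sum over the at most $32n^2/\delta$ triples $(j,i,\varsigma)$. The total is $O(n^{-3})$, which completes the proof of (G3).
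\end{proof}

\begin{lemma}\label{lem:linear}
On a good link, $1/\log n\le\|f_j\|\le M$ and $|H_{ji}(\Delta)|\le M^2\|\Delta\|$. Let $\tau,\beta\le\delta^{1/2}$. Displace the entities of tree $j$ by vectors $\Delta_v\in\RR^3$, of norm at most $\tau$ at the tips, at most $\beta$ at the tuners and $b_j$, and at most $\delta^{1/4}$ at the nodes. Suppose that every invariant changes by at most $\beta$. Then
\[
\|\Delta_v\|\le2M(\tau+\beta)\ \text{ for all nodes }v,\qquad
\Big\|\Delta_{o_j}-f_j\sum_iH_{ji}(\Delta_{g_i})\Big\|\le M^4(\tau^2+\beta).
\]
If the tips move by at most $\tau$ and the nodes are transported, then all transports succeed and these bounds hold with $\beta=0$.
\end{lemma}

\begin{proof}
Expanding the three invariants at a node $v$ gives
\begin{equation}\label{eq:expand}
\bm Y_v\Delta_v=-\begin{pmatrix}\ip{y_v}{\Delta_c}\\ \ip{y_v}{\Delta_{c'}}\\0\end{pmatrix}
-\begin{pmatrix}\ip{\Delta_v}{\Delta_c}\\ \ip{\Delta_v}{\Delta_{c'}}\\ \frac12\|\Delta_v\|^2\end{pmatrix}+\mathrm{err},
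\qquad\|\mathrm{err}\|\le\tfrac32\beta .
\end{equation}
The quadratic term has norm at most $\frac32\delta^{1/4}\|\Delta_v\|$. Since $\|\bm Y_v^{-1}\|\le M$ and $3M\delta^{1/4}\le1$, it can be absorbed into the left side. This gives
\[
\|\Delta_v\|+\beta\le\gamma_v\big(\max\{\|\Delta_c\|,\|\Delta_{c'}\|\}+\beta\big).
\]
Iterating and using (G2) proves the first bound.

Let $\Delta_v^{\rm lin}$ solve \eqref{eq:expand} with its last two terms deleted, starting from $\Delta_{g_i}$ at the tips and from zero at the tuners and $b_j$. Then $\Delta_{o_j}^{\rm lin}=f_j\sum_iH_{ji}(\Delta_{g_i})$. By the first bound, the deleted terms have norm at most $\frac32\beta'$, where $\beta'=\beta+4M^2(\tau+\beta)^2$. The same recursion, applied to $\Delta_v-\Delta_v^{\rm lin}$ with $\beta'$ in place of $\beta$, gives
\[
\|\Delta_{o_j}-\Delta_{o_j}^{\rm lin}\|\le2M\beta'\le M^4(\tau^2+\beta).
\]

The vector $-f_j$ is a column of $\bm Y_{o_j}^{-1}$, and $\ip{y_{v_{r-1}}}{f_j}=-1$. This gives both bounds on $\|f_j\|$. The linear recursion gives $\|f_j\|\,|H_{ji}(\Delta)|\le M\|\Delta\|$, and hence the bound on $H_{ji}$.

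For the last claim we argue from the bottom up. Let $\bm G$ be the Gram matrix of the children of $v$, and let $\sigma\in\RR^2$ be their inner products with $y_v$. Both the least eigenvalue of $\bm G$ and the quantity $\|y_v\|^2-\sigma^\top\bm G^{-1}\sigma$ are at least $M^{-2}$, because $\|\bm Y_v^{-1}\|\le M$. The transport is obtained by inverting the new Gram matrix and taking the square root of the new value of this quantity. It therefore exists, and is $M^{O(1)}$-Lipschitz in the children, on a neighborhood of radius $M^{-O(1)}$. By induction the children have moved by at most $2M\tau$. So the transport succeeds and $\|\Delta_v\|\le M^{O(1)}\tau\le\delta^{1/4}$. The first bound, applied to the subtree below $v$, improves this to $2M\tau$ and completes the induction.
\end{proof}

\begin{lemma}\label{lem:fold}
In step 1 of the sampler, arm $i$ refolded by $\varsigma_i$ has the prior law. The first sign of $\varsigma_i$ is $-1$ with probability at least $3/8$.
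\end{lemma}

\begin{proof}
Represent the increments in $(-\pi,\pi)$, and condition on their absolute values and on all heights and radii. The vector $\sigma$ of their signs is uniform. The signs $\sigma'$ after refolding are an independent draw from the law of $\sigma$ given the bin of the tip. So $\sigma'$ is uniform too, which proves the first claim.

Let $f_\pm$ be the conditional law of the bin given $\sigma_1=\pm1$, and let $\mu$ be the conditional mean of $\sigma_1$ given the bin. Then
\[
\PP(\sigma_1\ne\sigma_1')=\tfrac12(1-\E\mu^2),\qquad \E\mu^2\le\E|\mu|=\tfrac12\E\|f_+-f_-\|_1 .
\]
We bound the last term as in the leftover hash lemma \cite{ILL}. Up to exchanging the two, $f_\pm$ is the empirical law of the bins of the $2^{L-1}$ angles $\sum_s\varsigma_s\alpha_{i,s}$ with $\varsigma_1=\pm1$. Distinct sign vectors with the same first entry are linearly independent, so these angles are uniform and pairwise independent. By Cauchy--Schwarz, the expected $\ell_1$ distance from $f_\pm$ to the uniform law is at most $(\delta^{-1}/2^{L-1})^{1/2}=1/4$. Hence $\E\mu^2\le1/4$.
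\end{proof}

\begin{lemma}\label{lem:transport}
Fix old and new positions for the two children of a node, with invertible Gram matrices $\bm G$ and $\bm G'$. Suppose that $\theta=\|\bm G^{1/2}\bm G'^{-1}\bm G^{1/2}-\bm I\|\le1/2$. If $y\sim\cN(0,\bm I_3)$, then the transport of $y$ is within total variation $C\sqrt\theta$ of $\cN(0,\bm I_3)$.
\end{lemma}

\begin{proof}
Describe $y$ by its inner products $\sigma$ with the children, its squared norm, and its orientation. Their law is as follows: $\sigma\sim\cN(0,\bm G)$, the squared norm is $\sigma^\top\bm G^{-1}\sigma$ plus an independent $\chi_1^2$ variable, and the orientation is an independent uniform sign. If this triple had the corresponding law for $\bm G'$, then the transport would succeed and would be exactly Gaussian. It therefore suffices to compare the two laws of the triple.

The two laws of $\sigma$ are within total variation $C\theta$. Given $\sigma$, the two laws of the squared norm differ by a shift $x=\sigma^\top(\bm G'^{-1}-\bm G^{-1})\sigma$, and $\E|x|\le2\theta$. The $\chi_1^2$ density is decreasing, so this shift costs $\PP(\chi_1^2\le|x|)\le|x|^{1/2}$ in total variation. The total is at most $C\theta+\sqrt{2\theta}$.
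\end{proof}

\end{document}
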